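\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\soc}{Soc}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title[Recovering a closed group from its orbits]{Recovering a closed permutation group from its orbits in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $k$-closure of a permutation group $G$ on a finite set $\Omega$ is determined by the orbits of $G$ on $\Omega^k$. We prove that, for all $k$ above an absolute constant, it can be computed from these orbits in polynomial time, without knowing any element of $G$. For these $k$, this solves the schurity problem for $k$-ary coherent configurations. As applications, we obtain a nonadaptive reduction from search to decision for graph isomorphism, and a polynomial-time algorithm for the $k$-closure of the Galois group of a rational polynomial.
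\end{abstract}

\maketitle

\section{Introduction}

All groups and sets in this paper are finite, and all algorithms are deterministic.

Consider the problem of finding generators for the automorphism group $\aut(\fS)$ of a set $\fS$ of relations on an $n$-element set $\Omega$. For binary relations it is equivalent to graph isomorphism. Babai \cite{Babai} solved it in quasipolynomial time, and the best bound at present is $n^{O(\log n)}$, see \cite{HJ}. Combinatorial methods, such as the Weisfeiler--Leman algorithm, do not produce automorphisms. They produce a partition of $\Omega^k$, and in the best case its classes are the orbits of $\aut(\fS)$. Can the group be found efficiently in this best case? The classical reduction \cite{Mathon} does not answer the question. It needs the orbits of point stabilizers along a whole base, whereas the orbits on $\Omega^k$ show only those of the stabilizers of fewer than $k$ points.

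The natural setting for the question is Wielandt's method of invariant relations \cite{W69}. Two permutation groups on $\Omega$ are \emph{$k$-equivalent} if they have the same orbits on $\Omega^k$. The largest group $k$-equivalent to $G$ is its \emph{$k$-closure} $G^{(k)}$. A partition of $\Omega^k$, in particular a $k$-ary coherent configuration, is \emph{schurian} if its classes are the orbits of a permutation group. The map sending a group to its orbits is a bijection from the $k$-closed groups to the schurian partitions, and it is easy to compute. The \emph{schurity problem} is to recognize the schurian partitions and to invert this map.

Most earlier algorithms address the easier $k$-closure problem, in which generators of $G$ are given. It was solved in polynomial time for nilpotent, odd order and supersolvable groups when $k=2$ \cite{P94,EP01,PV20}, and for solvable groups when $k\ge3$ \cite{PV24}. Ponomarenko, Skresanov and Vasil'ev \cite{PSV} proved that for $k\geq4$ and $d\geq25$ the $k$-closure of a group with no section $\alt(d)$ has no such section, and they asked for a polynomial-time algorithm for these groups. Less is known when only the partition is given. The closest result is Ponomarenko's algorithm \cite{P13} for schurian antisymmetric coherent configurations, whose groups have odd order.

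Our main result places no restriction on the group and needs none of its elements.

\begin{theorem}\label{t:main}
There is an absolute constant $k_0$ with the following property. Given $k\ge k_0$ and a partition of $\Omega^k$, one can decide in time polynomial in $|\Omega|^k$ whether its classes are the orbits of a permutation group $G$ on $\Omega$ and, if so, find generators of $G^{(k)}$.
\end{theorem}

This answers the opening question for relations of arbitrary arities.

\begin{corollary}\label{c:aut}
Given a set $\fS$ of relations on $\Omega$ and the orbits of $\aut(\fS)$ on $\Omega^{k_0}$, one can find $\aut(\fS)$ in polynomial time. In particular, the automorphism group of a graph, and an isomorphism between two isomorphic graphs, can be found in polynomial time with one round of nonadaptive queries to the decision version of graph isomorphism.
\end{corollary}

\begin{corollary}\label{c:wl}
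Fix $m\ge k_0$, and consider the graphs for which the $m$-dimensional Weisfeiler--Leman algorithm partitions the $k_0$-tuples of vertices into the orbits of the automorphism group. In polynomial time one can recognize these graphs, find their automorphism groups, and test such a graph for isomorphism with an arbitrary graph.
\end{corollary}

Galois theory provides another situation in which the orbits of a group are available but its elements are not. No polynomial-time algorithm for the Galois group of a polynomial is known, see \cite[Section~3]{Lenstra}.

\begin{corollary}\label{c:galois}
Fix $k\ge k_0$. Given a square-free polynomial $f\in\mathbb{Q}[x]$, one can find in polynomial time the $k$-closure of its Galois group $G$, acting on the complex roots of $f$. Hence one can find the nonabelian composition factors of $G$, the socle of $G$ if $G$ is primitive, and $G$ itself if it is $k$-closed.
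\end{corollary}

Two examples show the limits of such statements.
\smallskip

(i) The groups $\alt(n)$ and $\sym(n)$ are $k$-equivalent for $n\ge k+2$. So the orbits cannot determine more than the closure.
\smallskip

(ii) For a group $H$, the relation $\{(a,b,c,ab^{-1}c): a,b,c\in H\}$ has the holomorph of $H$ as its automorphism group, and this group is transitive. So Corollary~\ref{c:aut} with $1$ in place of $k_0$ would compute $\aut(H)$ from the multiplication table of $H$ in polynomial time, which is an open problem.
\smallskip

We do not optimize $k_0$, and the case $k=2$ of Theorem~\ref{t:main} remains open. The proof uses the classification of finite simple groups.

Let us outline the argument. Luks's algorithm \cite{Luks} finds an automorphism group inside a given overgroup, but large nonabelian composition factors of the overgroup make it slow. We observe that these factors cost only polynomial time if the group being sought covers all of them (Section~\ref{s:pre}). So it suffices to construct an overgroup with no superfluous nonabelian composition factors. In Section~\ref{s:tuples} we show that every nonabelian composition factor of a permutation group is visible on tuples of bounded length. This plays the role that the unaffected stabilizers theorem plays in \cite{Babai}. In Section~\ref{s:env} we extend the overgroup from one system of blocks to the next, provided that the primitive group in between is known. The primitive groups are recovered in Section~\ref{s:proof}. Either they have a bounded base, or they preserve a product decomposition, or their points can be identified from a single set or classical geometry built out of short tuples. The idea of coordinatizing by such geometries comes from the model theory of finite structures \cite{CH}. Section~\ref{s:end} contains concluding remarks.

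\section{Preliminaries}\label{s:pre}

We write $G_{\bar a}$ for the pointwise stabilizer of a tuple $\bar a$, and $G^\Delta$ for the group induced on $\Delta$ by its setwise stabilizer. \emph{Bounded} means bounded by an absolute constant. We freely use the standard polynomial-time algorithms for permutation groups and their quotients, including those for composition series, chief series and centralizers of normal sections \cite{Seress,KaL}.

\subsection{Colorings and sorts}

The \emph{$k$-coloring} of $G\le\sym(\Omega)$ is the partition of $\Omega^k$ into $G$-orbits, with names (colors) attached to the classes. Isomorphisms of colorings must preserve the names. Thus the automorphism group of the $k$-coloring is $G^{(k)}$.

A \emph{sort of arity $a$} is a $G$-set together with an equivariant map onto it from a $G$-invariant subset of $\Omega^a$. Two $j$-tuples of elements of given sorts lie in the same orbit if and only if some of their preimages in $\Omega^{aj}$ do. So the $aj$-coloring of $G$ yields its $j$-coloring on any disjoint union of sorts of arity $a$. It also yields the $(j-i)$-coloring of the stabilizer of $i$ elements of these sorts. In the same way, $aj$-equivalent groups are $j$-equivalent on sorts of arity $a$. Passing to a system of blocks, or to the group induced on a block, does not reduce the length of the tuples.

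The overgroup $\langle G_{\bar a},g_1,\dots,g_j\rangle$ of $G_{\bar a}$ defines a system of blocks on the orbit $\bar a^G$. Its blocks are the connected components of the graph whose edges are the $G$-images of the pairs $(\bar a,\bar a^{g_i})$. So this system is specified by $j$ colors. In particular, a maximal chain of systems of blocks on any orbit can be found from the $2$-coloring.

\subsection{Full subgroups and atoms}

Let $\ell(X)$ be the product of the orders of the nonabelian composition factors of a group $X$. Intersecting a composition series of $X$ with a subgroup $H$ shows that $\ell(H)\le\ell(X)$. Equality holds if and only if $H$ covers every nonabelian factor of the series. In this case we call $H$ \emph{full} in $X$.

Suppose that $H$ is full in $X$. Then $H$ and $X$ have the same nonabelian composition factors, and $H$ covers every nonabelian chief factor of $X$. If $H\le Y\le X$, then $H$ is full in $Y$ and $Y$ is full in $X$. Fullness is preserved by homomorphisms and by intersection with a subnormal subgroup. Finally, $|X:H|$ is at most the product of the orders of the abelian composition factors of $X$.

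An \emph{atom} of $X$ is a perfect subnormal subgroup $L$ with a unique maximal normal subgroup. The simple quotient of $L$ is its \emph{head}. By Wielandt \cite{W39}, for each nonabelian factor $A/B$ of a composition series there is a unique minimal subnormal subgroup $L$ with $LB=A$, and this gives a bijection between these factors and the atoms. Consequently, if $R\trianglelefteq X$, then $L\mapsto LR/R$ is a bijection from the atoms not contained in $R$ to the atoms of $X/R$. It respects conjugation and identifies the heads. In particular, $R$ normalizes each such $L$ and centralizes its head.

Let $X$ be a permutation group. We say that a tuple $\bar a$ \emph{breaks} an atom $L$ if $X_{\bar a}$ normalizes $L$ and does not induce all inner automorphisms on its head. In this case $X_{\bar a}$ is not full in $X$.

\subsection{Primitive groups}

Let $\mu(T)$ be the least degree of a faithful permutation representation of $T$.

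\begin{proposition}\label{p:prim}
Let $P$ be a primitive group of degree $m>1$.
\begin{enumerate}[{\rm(i)}]
\item $P$ has a base of size at most $2\log|P|/\log m+25$.
\item $\soc(P^{(k)})=\soc(P)$ for $k\ge6$.
\item The product of the numbers $\mu(T)$ over the factors $T$ of a composition series of $P$ is less than $m^5$. In particular, a full subgroup of $P$ has index less than $m^5$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is proved in \cite{HLM}, and part (iii) in \cite{EMST}. Part (ii) follows from \cite[Theorem~2]{PS92} and the classification of $4$-transitive groups.
\end{proof}

In this paper a primitive group is called \emph{basic} if it is almost simple, or of simple diagonal type, or affine with a point stabilizer that is a primitive linear group over the prime field. The simple diagonal type includes the groups with two simple minimal normal subgroups. By Proposition~\ref{p:prim}(ii), the $k$-closure of a basic group is basic for $k\ge6$.

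By the O'Nan--Scott theorem \cite{LPS}, every other primitive group $P$ preserves a decomposition $\Omega=\Delta^t$, $t\ge2$, with the following properties. The group $P$ is transitive on the coordinates. The stabilizer of a coordinate induces a basic group on $\Delta$, called the \emph{component}. Finally, $P$ contains $N^t$ for a transitive group $N\le\sym(\Delta)$. We call such a decomposition \emph{standard}.

Let $i_1,\dots,i_j$ be distinct coordinates. Choose a point $x$, and points $y_b$ such that $y_b$ differs from $x$ exactly in those coordinates $i_s$ for which the $b$th binary digit of $s$ is $1$. These points determine $i_1,\dots,i_j$. Hence
\begin{equation}\label{e:code}
\text{the $j$-tuples of distinct coordinates form a sort of arity } 1+\lceil\log_2(j+1)\rceil .
\end{equation}
Closures with respect to partitions are used to the same effect in \cite{PSV}.

\subsection{Intersections}

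The next lemma is Luks's recursion \cite{Luks} with one additional step.

\begin{lemma}\label{l:luks}
Given $X,Z\le\sym(\Omega)$ such that $X\cap Z$ is full in $X$, one can find $X\cap Z$ in polynomial time.
\end{lemma}
\begin{proof}
Let $\pi:X\times Z\to X$ be the projection. Call $H\le X\times Z$ \emph{admissible} if $\{h:(h,h)\in H\}$ is full in $\pi(H)$. For a right coset $C$ of $H$ and a $\pi(H)$-invariant set $\Delta$, put
\[
C[\Delta]=\{(x,z)\in C:\ \alpha^x=\alpha^z\text{ for all }\alpha\in\Delta\}.
\]
This set is empty or a coset of the group $H[\Delta]$. If $H$ is admissible, then so are $H[\Delta]$ and the preimage in $H$ of any subnormal subgroup of $\pi(H)$. The group $X\times Z$ is admissible, so it suffices to compute $C[\Delta]$ for admissible $H$.

For $|\Delta|=1$ this is a point transporter problem. If $\pi(H)$ is intransitive on $\Delta$, process its orbits one after another. Otherwise $H$ acts primitively on a system of $m>1$ blocks in $\Delta$. Lift a composition series of this primitive group to $H=H_0\triangleright\dots\triangleright H_s$. We reduce the problem for a coset $H_iy$ to problems for cosets of $H_{i+1}$. Put $T=H_i/H_{i+1}$.

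If $T$ is cyclic, split $H_iy$ into $|T|=\mu(T)$ cosets. If $T$ is nonabelian, then $H_i[\Delta]$ covers $T$ by admissibility. Hence $(H_iy)[\Delta]$ is empty or meets every coset of $H_{i+1}$ in $H_iy$. Choose at most $\log_2|T|$ elements $g$ that generate $H_i$ modulo $H_{i+1}$, and solve the problem for $H_{i+1}y$ and for each $H_{i+1}gy$. If the answers are nonempty, then $H_{i+1}[\Delta]$ and the ratios of their representatives generate $H_i[\Delta]$. This uses at most $1+\log_2|T|\le\mu(T)^2$ cosets.

By Proposition~\ref{p:prim}(iii), we arrive at no more than $m^{10}$ cosets of $H_s$. For each of them we process the $m$ blocks one after another. Thus a set of size $|\Delta|$ gives rise to at most $m^{11}$ calls on sets of size $|\Delta|/m$, and the running time is polynomial.
\end{proof}

Taking for $Z$ the stabilizer of a partition, we can also find the subgroup of $X$ preserving a coloring of tuples of bounded length, whenever this subgroup is full.

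\section{Stabilizers of short tuples}\label{s:tuples}

The \emph{natural set} of $\alt(d)$ is $\{1,\dots,d\}$. For a quasisimple classical group with natural module $U$ of dimension $d$, the natural set consists of the singular $1$-subspaces of $U$, called \emph{natural points}. In the linear case all vectors are regarded as singular and mutually perpendicular. Orthogonal groups of odd dimension in characteristic $2$ are regarded as symplectic. We always assume that $d\ge20$.

\begin{lemma}\label{l:pin}
For nonzero singular vectors $e,y\in U$, there are at most four natural points such that every semilinear map fixing these points and the vector $e$ also fixes $y$. In the linear case the points can be chosen in any subspace of dimension at least $2$ containing $e$ and $y$.
\end{lemma}
\begin{proof}
Take a singular vector $z$ perpendicular to both $e$ and $y$ and proportional to neither. A map fixing $e$, $\langle z\rangle$ and $\langle e+z\rangle$ fixes $z$. If it also fixes $\langle y\rangle$ and $\langle z+y\rangle$, then it fixes $y$.
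\end{proof}

\subsection{Basic groups}

\begin{proposition}\label{p:basic}
There is a constant $c_0\ge2$ such that every basic group $P\le\sym(\Omega)$ either has a base of size at most $c_0$ or has the following structure. There are an alternating or quasisimple classical subgroup $S\le P$ with natural set $\Lambda$, and a tuple $\bar a\in\Omega^{c_0}$, such that:
\begin{enumerate}[{\rm(i)}]
\item $P_{\bar a}$ normalizes $S$, acts on $\Lambda$ (by semilinear maps in the classical case), and fixes a point of $\Lambda$;
\item for any distinct $v,v'\in\Omega$ there are at most eight points of $\Lambda$ such that no element of $P_{\bar a}$ fixing them maps $v$ to $v'$;
\item every atom of $P$ has a conjugate that is broken by $\bar a$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $m=|\Omega|$. By Proposition~\ref{p:prim}(i), we may assume that $|P|>m^C$ for a constant $C$ as large as we wish.
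\smallskip

\emph{Almost simple groups.} Let $S=\soc(P)$. By \cite{L84}, the inequality $|P|\ge m^9$ implies that $S$ is alternating and acts on subsets or on partitions into equal parts, or that $S$ is classical in a subspace action. The degree or dimension $d$ is large because $C$ is large. Part (iii) will follow from (i).

Let $S$ be alternating. For subsets, let $\bar a$ consist of two subsets that differ in one element. For partitions, the parts have size at least $3$, since otherwise $|P|\le m^3$. Let $\bar a$ consist of a partition $v$ and its images under $(1\,2)$ and $(1\,3)$, where $2$ and $3$ lie outside the part containing $1$. The singleton cells of the common refinement of $v$ and $v^{(1\,i)}$ are $\{1\}$ and $\{i\}$. So (i) holds in both cases. Distinct subsets are separated by one point and distinct partitions by two, which gives (ii).

Let $S$ be classical. The subspace actions are as follows \cite[Chapter~4]{KL}.

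(a) The members of $\Omega$ are totally singular subspaces, and $P$ contains no duality. In the linear case we may assume that their dimension is at most $d/2$, passing to the dual module if necessary. Take three members whose intersection is a point.

(b) The group $S$ is linear and $P$ contains a duality. The members are pairs $(Y,Y')$ with $\dim Y\le\dim Y'=d-\dim Y$, where $Y\le Y'$ or $U=Y\oplus Y'$. Take at most four members whose first components intersect in a point and whose second components span $U$. A duality fixing these members would map that point to $U$, so $P_{\bar a}$ contains no duality.

(c) The members are nondegenerate subspaces, which we may take of dimension at most $d/2$, or nonsingular points of an orthogonal space in characteristic $2$. Take a member $Y$ and a nonzero singular vector $e\in Y^\perp$. For a nonzero linear functional $\varphi$ on $Y$, the subspace $Y'=\{y+\varphi(y)e:y\in Y\}$ is the image of $Y$ under an Eichler transformation, so it lies in $\Omega$. The only singular point in the radical of $Y+Y'$ is $\langle e\rangle$. Take $\bar a=(Y,Y')$.

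(d) The group $S$ is symplectic in characteristic $2$, and the members are quadratic forms of one type polarizing to the given form. Take two distinct members. Their difference is the square of a linear functional, which determines a point.

This proves (i). A member of $\Omega$ is determined by the natural points lying in it in case (a), lying in its components in case (b), perpendicular to it in case (c), and singular for it in case (d). This proves (ii).
\smallskip

\emph{Diagonal groups.} Here $\soc(P)=T^d$, and $\Omega$ is the set of right cosets of the diagonal subgroup $D$. If $d>2$, the group induced on the simple factors is primitive, so it contains $\alt(d)$ or has order at most $4^d$ \cite{PS80}. As $m=|T|^{d-1}$ and $C$ is large, it contains $\alt(d)$ and $d$ is large. The stabilizer of the point $D$ lies in $\aut(T)\times\sym(d)$ and contains the inner automorphisms of $T$. Since $\out(T)$ is solvable, it contains $S=\alt(d)$.

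Let $x,y$ generate $T$, and let $\bar a$ consist of $D$, $D(x,1,\dots,1)$ and $D(y,1,\dots,1)$. Then $P_{\bar a}$ consists of coordinate permutations that fix the first coordinate. This gives (i). The point $D(v_1,\dots,v_d)$ is determined by the elements $v_1^{-1}v_i$, and the $i$th of them is preserved by permutations fixing $1$ and $i$. This gives (ii). The atoms are the $d$ conjugate simple factors and one atom with head $\alt(d)$. The group $P_{\bar a}$ centralizes the first factor and fixes a natural point of $\alt(d)$, so (iii) holds.
\smallskip

\emph{Affine groups.} Let $P=V\rtimes P_0$, where $V$ is a space over $\F_p$. We first find a dominant component of $P_0$ by a standard argument, cf.~\cite{LS}. Let $E$ be a maximal subfield of $\End(V)$ normalized by $P_0$. Let $H$ be the centralizer of $E$ in $P_0E^\times$, and put $r=\dim_EV$. By primitivity and the maximality of $E$, the space $V$ is a multiple of an absolutely irreducible $E$-module for the generalized Fitting subgroup $F^*(H)$, and $C_H(F^*(H))=E^\times$. That module is a tensor product of a module of dimension $d_0$ for $F(H)$, where $|F(H):E^\times|=d_0^2$, and modules of dimensions $d_1\ge\dots\ge d_s\ge2$ for the components $S_1,\dots,S_s$ of $H$. So $d_0d_1\cdots d_s\le r$. Since $H/E^\times$ acts faithfully on $F^*(H)$,
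\[
|P_0|\le |V|^{O(1)}\prod_{i=1}^s|\aut(S_i)|.
\]
We have $|\aut(S_i)|\le|S_i|^2\le|E|^{2d_i^2}$ and $\sum_{i\ge2}d_i^2\le d_1\sum_{i\ge2}d_i\le r$. Hence $s\ge1$, and $S=S_1$ has order greater than $|V|^{C'}$, where $C'$ tends to infinity with $C$. The other components are smaller, so $S\trianglelefteq P_0$.

By Liebeck's bound \cite{L85}, see also \cite[Theorem~5.2.4]{KL}, an absolutely irreducible quasisimple subgroup of $\GL_{d_1}(E)$ has order at most $|E|^{O(d_1)}$ unless it is a classical group on its natural module over a subfield, or an alternating group on its fully deleted permutation module. So $S$ is of one of these two kinds. Let $U$ be the module in question over its field of definition $\F$, and write $V=U\otimes_{\F}W$ with $S$ acting trivially on $W$. Since $|S|\le|\F|^{(\dim U)^2}$, we have $\dim U>C'\dim W$. Every element of $P_0$ has the form $g\otimes h$, where $g$ and $h$ are semilinear and $g$ normalizes $S$.

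Choose a basis $w_i$ of $W$ and equally many independent vectors $u_i\in U$. Choose $A,B$ that generate $\End_\F(W)$ as an $\F_p$-algebra. Include in $\bar a$ the vectors
\[
0,\qquad x=\sum_i u_i\otimes w_i,\qquad x(1\otimes A),\qquad x(1\otimes B).
\]
If $g\otimes h$ fixes them, then $h$ commutes with $A$ and $B$, so $h$ is a scalar. Hence every element of $P_{\bar a}$ has the form $g\otimes1$ with $g$ linear. Write the vectors of $V$ as $v=\sum v_i\otimes w_i$. Distinct vectors $v,v'$ have $v_i\ne v_i'$ for some $i$.

In the classical case add to $\bar a$ a vector $e\otimes w_1$ with $e\ne0$ singular. This gives (i). The vector $v_i$ is a sum of at most two singular vectors, so Lemma~\ref{l:pin} gives (ii).

In the alternating case $g$ is a scalar multiple of a permutation of the basis $\varepsilon_1,\dots,\varepsilon_d$ of the permutation module. Add to $\bar a$ the vectors $(\varepsilon_1-\varepsilon_2)\otimes w_1$ and $(\varepsilon_1-\varepsilon_3)\otimes w_1$. Then the permutation fixes $1$ and the scalar is $1$, which gives (i). Some difference of two coordinates takes different values on $v_i$ and $v_i'$, which gives (ii).

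Finally, the atoms of $P$ correspond to those of $P_0$. The atom corresponding to $S$ is broken by (i). Every other atom of $P_0$ centralizes $S$. So it lies in $1\otimes\GL(W)$ and is centralized by $P_{\bar a}$. This proves (iii).
\end{proof}

\subsection{Arbitrary groups}

From now on $c=c_0+2$ and $k_1=c(c+7)$.

\begin{proposition}\label{p:break}
Every atom $L$ of a permutation group $X$ is broken by a tuple of $c$ points.
\end{proposition}
\begin{proof}
We use induction on the degree. Take an orbit on which $L$ acts nontrivially and a maximal chain of systems of blocks on it. Consider the coarsest system on which $L$ acts nontrivially. There is a block $B$ of the preceding system such that $L$ stabilizes $B$ and acts nontrivially on the set $\Phi$ of blocks inside $B$. Then $L$ is an atom of the stabilizer of $B$, and $L^\Phi$ is an atom of the primitive group $X^\Phi$. If a tuple of blocks breaks $L^\Phi$, then any tuple of their representatives breaks $L$. So we may assume that $X$ is primitive.

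For basic groups, use a base or Proposition~\ref{p:basic}(iii). In both cases $c_0$ points suffice. Otherwise take a standard decomposition $\Delta^t$. If $L$ moves some coordinate, then by induction its image in $\sym(t)$ is broken by $c$ coordinates. By \eqref{e:code}, these are fixed by the stabilizer of $1+\lceil\log_2(c+1)\rceil\le c$ points. If $L$ fixes all coordinates, it maps to an atom of the component at some coordinate $i$. This atom is broken by $c_0$ elements of $\Delta$. Take $c_0$ points having these $i$th entries, and two points that differ only in coordinate $i$.
\end{proof}

Let $L$ be an atom of $X$ with head $T$, and let $C_L$ be the kernel of the action of $N_X(L)$ on $T$. Choose a $c$-tuple $\bar a$ that breaks $L$. The coset spaces of $N_X(L)$ and of $X_{\bar a}C_L$ in $X$ are sorts of arity $c$. The first is the set of conjugates of $L$. The second maps onto the first, and we denote its fiber over a conjugate $M$ of $L$ by $\Psi_M$. The almost simple group $N_X(L)/C_L$ acts faithfully on $\Psi_L$, and its socle $T$ has no fixed points there.

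\begin{proposition}\label{p:full}
If $G\le X$ are $k_1$-equivalent, then $G$ is full in $X$.
\end{proposition}
\begin{proof}
Construct the sets $\Psi_M$ for all atoms $M$ of $X$. Let $T$ be a simple factor of a nonabelian chief factor $R/R_0$ of $X$, and let $L\le R$ be the corresponding atom. Let $\Sigma$ be the set of fixed points of $L$ in the union of all the $\Psi_M$. Put $H=N_G(L)$, and note that $H$ acts on $\Sigma$.
\smallskip

\emph{Claim. For each tuple $\bar\sigma$ of at most $c$ elements of $\Sigma$, the group $H_{\bar\sigma}$ induces all inner automorphisms on $T$.} The groups $H_{\bar\sigma}$ and $N_X(L)_{\bar\sigma}$ are $6$-equivalent on $\Psi_L$. The second contains $L$, so it induces on $\Psi_L$ an almost simple group with socle $T$. Take a $T$-orbit in $\Psi_L$ and a system of maximal proper blocks for its stabilizer in that group. On this system we obtain two $6$-equivalent primitive groups, the larger of which is almost simple with socle $T$. By Proposition~\ref{p:prim}(ii), the smaller one contains $T$. The claim follows.
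\smallskip

Taking the empty tuple, we obtain an atom $L'$ of $H$ that maps onto the group of inner automorphisms of $T$. Its head is $H$-isomorphic to $T$. If $L'$ acted nontrivially on $\Sigma$, then Proposition~\ref{p:break} for $H^\Sigma$ would contradict the claim. So $L'$ fixes $\Sigma$ pointwise.

Let $N$ be the pointwise stabilizer in $X$ of all $\Psi_M$ with $M\not\le R$. Then $R\le N\trianglelefteq X$, and $N$ contains no atom outside $R$. Hence $N/R$ is solvable. These sets $\Psi_M$ lie in $\Sigma$, so $L'\le N$, and $L'\le R$ because $L'$ is perfect. The sets $\Psi_M$ belonging to the other simple factors of $R/R_0$ also lie in $\Sigma$. So $L'$ centralizes these factors, and $L'R_0/R_0=T$. Since $T$ was arbitrary, $G$ covers $R/R_0$.
\end{proof}

\section{Envelopes}\label{s:env}

An \emph{envelope} of $G$ on a $G$-set $\Sigma$ is a group $X\le\sym(\Sigma)$ that contains $G^\Sigma$ as a full subgroup. By Lemma~\ref{l:luks}, we may replace an envelope by its subgroup preserving any given $G$-invariant relation of bounded arity. In particular, we assume that envelopes preserve the orbits of $G$.

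A \emph{fibration} over $\Sigma$ is a $G$-set $\Lambda$, disjoint from $\Sigma$, with an equivariant map onto an orbit $\Sigma_0\subseteq\Sigma$. A \emph{chart} for it consists of an envelope $P$ of $G^\Phi$ on one fiber $\Phi$, together with bijections from $\Phi$ to all the fibers. We require that each element of $G$, read through these bijections, maps each fiber to its image by an element of $P$. We write $P\wr X$ for the group of permutations of $\Sigma\cup\Lambda$ that act on $\Sigma$ by an element of $X$, permute the fibers accordingly, and have this property. It contains $G^{\Sigma\cup\Lambda}$, but need not be an envelope.

In this section we are given an envelope $X$ on $\Sigma$, a fibration $\Lambda$ and a chart. The kernel of $G$ on $\Sigma$ is denoted by $N$.

\subsection{Solvable kernels}

\begin{lemma}\label{l:solv}
Suppose that the $(k_1+c)$-coloring of $G$ on $\Sigma\cup\Lambda$ is given. In time polynomial in $|\Sigma\cup\Lambda|$ and $|P:G^\Phi|$, one can decide whether $N^\Phi$ is solvable and, if so, find an envelope of $G$ on $\Sigma\cup\Lambda$.
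\end{lemma}
\begin{proof}
Let $\Phi_s$ be the fiber over $s\in\Sigma_0$, with $\Phi=\Phi_o$. For $\bar\sigma\in\Sigma^{k_1}$, let $f(s,\bar\sigma)$ be the function on $\Phi_s^c$ that sends $\bar\varphi$ to the color of $(\bar\sigma,\bar\varphi)$. Put
\[
\A_s=\{f(s,\bar\sigma):\bar\sigma\in\Sigma^{k_1}\},\qquad \A=\bigcup_{s\in\Sigma_0}\A_s.
\]
The map $f$ is $G$-equivariant. Hence $G^\Phi$ stabilizes $\A_o$, and the $P$-orbit of $\A_o$ has length at most $|P:G^\Phi|$. Every $\A_s$, read through the chart, belongs to this orbit. Compute the orbit, adjust the bijections so that they map $\A_o$ to $\A_s$, and replace $P$ by the stabilizer of $\A_o$. We still have a chart, and now $P\wr X$ acts on $\A$. Compute the kernel $Y$ of $P$ on $\A_o$. Clearly $N^\Phi\le Y$.
\smallskip

\emph{Claim. If $N^\Phi$ is solvable, then so is $Y$.} Put $Y_0=Y\cap G^\Phi$, and let $\widetilde Y$ be its preimage in $G_o$. Then $N\le\widetilde Y\trianglelefteq G_o$. Fix $\bar\varphi\in\Phi^c$. For $y\in\widetilde Y$, the tuples $(\bar\sigma,\bar\varphi)$ and $(\bar\sigma,\bar\varphi^y)$ have the same color. Hence so do $(\bar\sigma,\bar\varphi)$ and $(\bar\sigma^{y^{-1}},\bar\varphi)$. Thus $G_{\bar\varphi}$ and $\widetilde YG_{\bar\varphi}$ are $k_1$-equivalent on $\Sigma$. By Proposition~\ref{p:full}, $NG_{\bar\varphi}$ is full in $\widetilde YG_{\bar\varphi}$.

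Restrict to $\Phi$. Since $N^\Phi$ is solvable, $(G_{\bar\varphi})^\Phi$ is full in $Y_0(G_{\bar\varphi})^\Phi$. Hence $(Y_0)_{\bar\varphi}$ is full in $Y_0$. This holds for every $\bar\varphi$, so $Y_0$ has no atoms by Proposition~\ref{p:break}. As $Y_0$ is full in $Y$, the claim follows.
\smallskip

So $N^\Phi$ is solvable if and only if $Y$ is. Suppose that it is. Replace $X$ by its subgroup preserving the partition of $\Sigma_0\times\Sigma^{k_1}$ into the fibers of $f$. Then $X$ acts on $\A$ through $f$, and we regard it as a subgroup of $\sym(\Sigma\cup\A)$. Let $Z$ be the group induced by $P\wr X$ on the same set. Both groups contain the image of $G$, so Lemma~\ref{l:luks} finds $X\cap Z$. Its preimage $X'$ in $P\wr X$ contains $G^{\Sigma\cup\Lambda}$. The kernel of $X'\to X\cap Z$ is a direct power of $Y$, so it is solvable. Hence $\ell(X')\le\ell(X)=\ell(G^\Sigma)$, and $X'$ is an envelope.
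\end{proof}

\subsection{Almost simple fibers}

\begin{lemma}\label{l:simple}
Suppose that $P$ is almost simple, and that the $(k_1+c+2)$-coloring of $G$ on $\Sigma\cup\Lambda$ is given. Then an envelope of $G$ on $\Sigma\cup\Lambda$ can be found in polynomial time.
\end{lemma}
\begin{proof}
Let $T=\soc(P)$. We have $T\le G^\Phi$, the group $\out(T)$ is solvable, and $|\out(T)|=O(\log|T|)$. So Lemma~\ref{l:solv} runs in polynomial time, and we are done if $N^\Phi$ is solvable. Otherwise $N^\Phi\ge T$, because $N^\Phi\trianglelefteq G^\Phi$. Let $T_s$ be the copy of $T$ on the fiber $\Phi_s$, and put $B=\prod_sT_s$. The last term $D$ of the derived series of $N^\Lambda$ is a subdirect product in $B$. So $\Sigma_0$ is partitioned into classes such that $D$ is the direct product of one diagonal subgroup for each class. Within a class, the diagonal is given by isomorphisms $\theta_{su}:T_s\to T_u$.

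We first find $D$. Let $s\ne u$. If they lie in different classes, the kernel of $G_{s,u}$ on $\Phi_s$ induces at least $T_u$ on $\Phi_u$. If they lie in the same class, this kernel centralizes $T_s$, hence also $T_u$, and so it is trivial on $\Phi_u$. Apply Lemma~\ref{l:solv} to $G_{s,u}$, with the envelope $P$ on $\Phi_s\cup\{u\}$ and the single fiber $\Phi_u$. This decides which case occurs. In the second case it returns an envelope inside $P\times P$ with only one nonabelian composition factor. The last term of its derived series is the graph of $\theta_{su}$.

Next we find the normalizer of $D$ in $P\wr X$. This group acts on the triples $(s,u,[\theta])$, where $\theta:T_s\to T_u$ is an isomorphism taken modulo inner automorphisms. There are polynomially many triples. Equality of two triples can be tested in polynomial time, because an element of $T$ inducing a given automorphism is determined on a $T$-orbit by the image of one point. So we can compute the action of $P\wr X$ on the orbits of the triples $(s,u,[\theta_{su}])$. The group $B$ acts trivially on them, and the image of $G$ is full in $(P\wr X)/B$. By Lemma~\ref{l:luks}, we can find the stabilizer $X''$ of the set of all triples $(s,u,[\theta_{su}])$.

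For each generator $x$ of $X''$, the group $D^x$ is conjugate to $D$ under $B$, and a conjugating element can be found coordinate by coordinate. Correct $x$ by this element, so that it normalizes $D$. Since $N_B(D)=D$, the corrected generators and $D$ generate $X'=N_{X''}(D)$. This group contains $G^{\Sigma\cup\Lambda}$, and $X'/D\cong X''/B$. Hence
\[
\ell(X')\le\ell(D)\ell(X)=\ell(D)\ell(G^\Sigma)\le\ell(G^{\Sigma\cup\Lambda}).\qedhere
\]
\end{proof}

\subsection{Primitive fibers}

Put $k_2=c(k_1+c+2)$.

\begin{proposition}\label{p:ext}
Suppose that $P$ is primitive and $k_1$-equivalent to $G^\Phi$, and that the $k_2$-coloring of $G$ on $\Sigma\cup\Lambda$ is given. Then an envelope of $G$ on $\Sigma\cup\Lambda$ can be found in polynomial time.
\end{proposition}
\begin{proof}
By Proposition~\ref{p:prim}(iii), $|P:G^\Phi|<|\Phi|^5$. Go down a chief series of $P$, adding sorts of arity $c$ to $\Sigma$ and maintaining an envelope. Here $N$ denotes the kernel of $G$ on the enlarged set. When we reach a chief factor $R/R_0$, the group $N^\Phi R/R$ will be solvable. If $R/R_0$ is abelian, there is nothing to do.

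Otherwise let $L$ be the atom corresponding to a simple factor $T$ of $R/R_0$. Its normalizer and $C_L$ are the normalizer and the centralizer of $T$ in $P$, so they can be computed. Find a tuple in $\Phi^c$ that breaks $L$ by exhaustive search. Form the two $P$-sorts described before Proposition~\ref{p:full}, and copy them to all fibers using the chart. We obtain transitive $G$-sorts of arity $c$ and fibrations
\[
\Psi\longrightarrow I\longrightarrow\Sigma_0 .
\]
The chart for $\Lambda$ induces charts for both. For $I$ the group of the chart is a quotient of $P/R$, and $N$ acts on each fiber as a solvable group. So we can add $I$ by Lemma~\ref{l:solv}. For $\Psi$ the group of the chart is the almost simple group $N_P(L)/C_L$. It is an envelope because $G^\Phi$ covers $R/R_0$. So we can add $\Psi$ by Lemma~\ref{l:simple}.

Now $N^\Phi$ centralizes $R/R_0$. Hence $N^\Phi\cap R\le R_0$, and $N^\Phi R_0/R_0$ is solvable. At the end of the series $N^\Phi$ is solvable, and we add $\Lambda$ by Lemma~\ref{l:solv}. Finally, restrict the envelope to the original set $\Sigma\cup\Lambda$.
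\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

In the procedures below, to \emph{guess} an object means to try each of polynomially many candidates. Each attempt is stopped after a number of steps that suffices for a correct guess. Every bijection produced is checked against the colorings and is discarded unless it is an isomorphism. So it is enough to show that correct guesses produce a set of isomorphisms from which all the others can be generated.

\subsection{Basic groups}

\begin{lemma}\label{l:basicalg}
There is a constant $k_3\ge6$ such that the following holds for each fixed $k\ge k_3$. Given the $k$-coloring of a basic group on $\Omega$ and an isomorphic coloring on $\Omega'$, one can find the coset of all isomorphisms between them in polynomial time.
\end{lemma}
\begin{proof}
The automorphism group $P$ of the first coloring is basic. Let $A$ be a set of elements of sorts of bounded arity. Say that $v$ is \emph{determined} by $A$ if, for every other element $v'$ of its sort, some tuple $\bar x$ of bounded length from $A$ gives $(\bar x,v)$ and $(\bar x,v')$ different colors. If an isomorphism is known on $A$, its value at $v$ can then be found by comparing colors. This can be iterated. If $P$ has a base of size at most $c_0$, we guess the base and its image, and we are done.

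Otherwise take $S$, $\Lambda$ and $\bar a$ from Proposition~\ref{p:basic}, and let $\lambda\in\Lambda$ be fixed by $P_{\bar a}$. Put $M=P_{\bar a}S$, so that $M_\lambda=P_{\bar a}S_\lambda$. The coset space of $M_\lambda$ in $P$ is a sort of arity $c_0$, and $\Lambda$ is a block in it with stabilizer $M$. Both $S$ and $S_\lambda$ have a bounded number of generators \cite{BLS}. So this sort and the system of blocks containing $\Lambda$ are specified by a bounded number of colors. We guess these colors and the block $\Lambda$. In the classical case, $S$ is transitive on the triples of distinct points of a totally singular line, and we guess their color too. This gives the lines, the perpendicularity relation and, in the linear case, the subspaces. The same colors define the corresponding objects for $\Omega'$.

A \emph{frame} is a sequence in $\Lambda$ of the following form.
\begin{itemize}
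\item In the alternating case it consists of $d-2$ distinct points.
\item In the linear case it consists of independent points $p_1,\dots,p_{d-1}$, where each $p_i$ with $i\ge2$ is followed by a third point $p_i'$ of the line $p_1p_i$.
\item In the other cases it consists of pairs $p_i,q_i$ of nonperpendicular points, each pair perpendicular to the earlier pairs. Each pair with $i\ge2$ is followed by a third point $p_i'$ of the line $p_1p_i$. The number of pairs is the Witt index minus $2$.
\end{itemize}
Any initial segment of a frame can be completed greedily. In the classical cases we can write $p_i=\langle e_i\rangle$, $p_i'=\langle e_1+e_i\rangle$ and $q_i=\langle f_i\rangle$, where the $e_i,f_i$ are hyperbolic pairs. By Witt's theorem, $S$ is transitive on frames. Indeed, the determinant, the spinor norm and the Dickson invariant can be adjusted on the unused part of $U$. Transitivity is clear in the alternating case.
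\smallskip

\emph{Claim. A frame and a bounded number of additional points of $\Lambda$ determine all of $\Lambda$, possibly after iteration.} In the alternating case, add the two remaining points.

In the classical case, extend the $e_i$, and the $f_i$ if present, to a basis of $U$ by a bounded number of singular vectors. Represent an element of $M$ fixing $p_1$ by a semilinear map that fixes $e_1$. By Lemma~\ref{l:pin}, we can choose the additional points so that such a map, if it fixes them, also fixes the new basis vectors, the vector $f_1$ if present, and $\omega e_1$ for a generator $\omega$ of the field. The map is then linear, and it is an isometry if there is a form. If it also fixes $p_i$ and $p_i'$, it fixes $e_i$. If it fixes $q_i$ as well, it fixes $f_i$. So each basis vector is fixed by the stabilizer of a bounded tuple of the available points.

If there is a form, two distinct points are separated by the ratio of their scalar products with some two basis vectors. This proves the claim in that case. In the linear case, the points of $\langle e_1,e_2\rangle$ are determined. Suppose that the points of $\langle e_1,\dots,e_{i-1}\rangle$ have been determined. By Lemma~\ref{l:pin}, each vector $u$ of this subspace is fixed by the stabilizer of a bounded tuple of determined points. Hence each point $\langle u+\alpha e_i\rangle$ is determined. The claim follows by induction.
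\smallskip

By Proposition~\ref{p:basic}(ii), all points of $\Omega$ are determined by $\Lambda$ and $\bar a$. Fix a frame $\mathcal F$ in $\Lambda$. By guessing $\bar a$, the additional points and their images, we can list all isomorphisms that map $\mathcal F$ to any prescribed sequence.

For each block $\Lambda'$ of the corresponding system for $\Omega'$, construct one frame in $\Lambda'$, and list the isomorphisms mapping $\mathcal F$ to it. As $S$ is transitive on frames, these lists meet the coset $Sg$ for every isomorphism $g$. Next, for each initial segment of $\mathcal F$ and each point that may follow it, complete the resulting sequence to a frame, and list the automorphisms mapping $\mathcal F$ to that frame. Also list the automorphisms fixing $\mathcal F$. These lists contain transversals for the stabilizer chain of $S$ along $\mathcal F$, as well as its last term. So they generate a group containing $S$. Together, the two collections generate the coset of all isomorphisms.
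\end{proof}

\subsection{Primitive groups}\label{ss:prim}

Put $k_0=2\max\{k_2,k_3\}$. We are given the $k_0$-coloring of a primitive group on a set $\Omega$ of size $m$, and we want its automorphism group $P$. We may call the general algorithm of Subsection~\ref{ss:gen} on sets of size at most $\log_2m$.

If $P$ is basic, Lemma~\ref{l:basicalg} applies. Otherwise let $\Omega=\Delta^t$ be a standard decomposition for $P$. Guess the color of a pair of points that differ in one coordinate, and let $\Gamma$ be the undirected graph defined by this color. It is connected because $P$ is primitive. Since $P$ contains $N^t$ with $N$ transitive, $\Gamma$ is a Cartesian product of $t$ connected graphs on $\Delta$.

A connected graph has a unique finest decomposition as a Cartesian product, which can be found in polynomial time \cite{FHS}. Every other decomposition is obtained by grouping its factors \cite{IK}. There are at most $\log_2m$ prime factors. So we can guess the set of those that make up the first coordinate. The prime factors form a sort of arity $2$, and this set is a block in it. Its system of blocks is therefore determined by the colors. Thus we obtain the standard decomposition.

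Let $\Sigma$ be the set of coordinates and let $\Lambda=\Sigma\times\Delta$. These are sorts of arity $2$, so we know the $(k_0/2)$-coloring of $P$ on $\Sigma\cup\Lambda$. By \eqref{e:code}, we also know the $k_0$-coloring of $P^\Sigma$. The general algorithm finds $(P^\Sigma)^{(k_0)}$, which is an envelope by Proposition~\ref{p:full}.

The component of $P$ is basic. Lemma~\ref{l:basicalg} finds its $(k_0/2)$-closure and isomorphisms between the colorings of the fibers of $\Lambda\to\Sigma$. By Proposition~\ref{p:full}, these form a chart. Proposition~\ref{p:ext} now gives an envelope of $P$ on $\Sigma\cup\Lambda$. It acts on $\Omega=\Delta^\Sigma$ as an envelope of $P$, and Lemma~\ref{l:luks} finds $P$ inside it.

We can also find an isomorphism from the given coloring to an isomorphic coloring on $\Omega'$. If $P$ is regular, use Lemma~\ref{l:basicalg}. Otherwise color each $k_0$-tuple in $\Omega\times\Omega'$ by the unordered pair of the colors of its two projections. This is the coloring of the primitive group $P\wr\sym(2)$ in product action, so we can find its automorphism group. One of the generators interchanges the two coordinates. It induces an isomorphism $\Omega\to\Omega'$, as one sees from the tuples whose second projection is constant.

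\subsection{The general case}\label{ss:gen}

Suppose that we are given the $k_0$-coloring of a group $G$ of degree $n$. We may assume that $G=G^{(k_0)}$. For bounded $n$ we use exhaustive search.

Find a maximal chain of systems of blocks on each orbit. Start with the set $\Sigma$ of orbits and the trivial envelope. Add the systems to $\Sigma$ one at a time, going from coarser to finer. Each new system is a fibration over the preceding one, and $G$ induces a primitive group on each fiber. By Subsection~\ref{ss:prim}, we can find the $k_0$-closure of this group and isomorphisms between the colorings of the fibers. By Proposition~\ref{p:full}, they form a chart. Proposition~\ref{p:ext} then extends the envelope to the new system. At the end we have an envelope of $G$ on $\Omega$, and Lemma~\ref{l:luks} finds $G$ as its subgroup preserving the coloring.

Every step takes polynomial time, apart from the recursive calls, which are made on sets of size at most $2\log_2n$. So the running time satisfies $\tau(n)\le n^{O(1)}(1+\tau(2\log_2n))$, and it is polynomial.

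Now let $k\ge k_0$. From the $k$-coloring of $G$ we obtain the $k_0$-coloring, and hence $G^{(k_0)}$. By Proposition~\ref{p:full}, $G^{(k)}$ is full in $G^{(k_0)}$. So Lemma~\ref{l:luks}, applied to the action on $\Omega^k$, finds $G^{(k)}$. Finally, given an arbitrary partition of $\Omega^k$, run this algorithm within its time bound. The partition is schurian if and only if the algorithm returns a group whose orbits are the given classes. This completes the proof. \qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{c:aut}]
Let $G=\aut(\fS)$. By Theorem~\ref{t:main} and Proposition~\ref{p:full}, we can find an envelope $X$ of $G$. For a relation $s\in\fS$, let $s_i$ be the set of initial segments of length $i$ of its tuples. If $X$ preserves $s_i$, then it acts on $s_i\times\Omega$, and Lemma~\ref{l:luks} finds its subgroup preserving $s_{i+1}$. Doing this for all $i$ and $s$ gives $G$.

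Whether two $k_0$-tuples of vertices of a graph lie in the same orbit is a single isomorphism question for vertex-colored graphs, and hence for ordinary graphs. All these questions can be asked at once. To find an isomorphism between two graphs, apply this to their disjoint union, after taking complements if necessary to make them connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:wl}]
The automorphism group of the Weisfeiler--Leman coloring of $k_0$-tuples is the automorphism group $G$ of the graph. So Theorem~\ref{t:main} recognizes the graphs in question and finds $G$.

Given a second graph, compute its coloring with the same names. Color each $k_0$-tuple in the disjoint union of the vertex sets by an unordered pair, which records for each graph the positions falling in that graph and the color of the resulting subtuple. If the graphs are isomorphic, this is the coloring of $G\wr\sym(2)$. Theorem~\ref{t:main} then gives a generator that interchanges the graphs, and this generator is an isomorphism. If no such generator is obtained, the graphs are not isomorphic.
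\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:galois}]
Let $\alpha_1,\dots,\alpha_n$ be the roots of $f$. Choose integers $b_1,\dots,b_k$ of polynomial size such that the $n^k$ sums $b_1\alpha_{i_1}+\dots+b_k\alpha_{i_k}$ are distinct. The polynomial with these roots is rational and has polynomial size. Factor it by \cite{LLL}, and match its roots with the factors numerically. The factors correspond to the orbits of $G$ on $k$-tuples. Now apply Theorem~\ref{t:main}, and then Propositions~\ref{p:full} and~\ref{p:prim}(ii).
\end{proof}

\section{Concluding remarks}\label{s:end}

\subsection{}
If generators of $G$ are known, then so are its orbits on tuples. Thus Theorem~\ref{t:main} includes, for $k\ge k_0$, the computational problem posed at the end of \cite{PSV}.

\subsection{}
It would be interesting to know the least possible value of $k_0$, and above all whether it is $2$. Our method meets an obstacle already for primitive groups with a base of bounded size. From long enough tuples such a group can simply be read off. From pairs alone, one would first have to recover the orbits of the stabilizers of several points.

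\subsection{}
Corollary~\ref{c:galois} does not compute the Galois group in general. By Proposition~\ref{p:full}, the remaining gap between $G$ and $G^{(k)}$ involves only abelian composition factors. Example (i) shows that orbits on tuples of bounded length cannot close this gap, so further arithmetic information is needed.

\end{document}
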